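\documentclass[a4paper,10pt]{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\stab}{\operatorname{stab}}

\title{\bf Torsion in the Morava $E$-theories of finite classical groups\\ in their defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

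\begin{document}
\maketitle

\begin{abstract}
The Morava $E$-theory of $BGL_d(\Fq)$ at a prime $p$ is known to be free and even when $p\nmid q$. We show that this fails when $p\mid q$. At every prime and every height $n\geq 3$, each classical group over $\Fq$ of dimension $d\geq Cp^{3/2}$ has Morava $K$-theory in odd degrees, and its $E$-theory has torsion of order at least $q^{\varepsilon d^2/p^3}$. Here $C$ and $\varepsilon$ are absolute constants. This covers all finite simple groups of Lie type of large rank in characteristic $p$. The proof shows that, if there were little torsion, there would be more generalised characters than the ordinary cohomology of the group can account for. We also show that at heights $n\geq2$ each $BGL_a(\Fq)$ is a $K(n)$-local retract of $BGL_d(\Fq)$ for all large $d$.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Overview}

\subsection{Background}

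Fix a prime $p$ and a height $n$, and let $E$ and $K(n)$ be the corresponding Morava theories. For a finite group $G$, the character theory of Hopkins, Kuhn and Ravenel (\cite{HKR}) determines $E^*(BG)$ once $p$ is inverted. Integral calculations usually begin by showing that $K(n)^*(BG)$ lies in even degrees. Then $E^*(BG)$ is free, so a class is determined by its restrictions to abelian subgroups.

For $GL_d(\Fq)$ with $p\nmid q$ this method works well. Tanabe (\cite{Tanabe}) proved evenness. Marsh (\cite{Marsh}) lifted Tanabe's presentation to $E$-theory, and used detection on abelian subgroups to describe the ring when $d\leq p$ and $p\mid q-1$. Hutchinson, Marsh and Strickland (\cite{HMS}) went on to treat all $d$, for odd $p$ dividing $q-1$.

Much less is known when $q$ is a power of $p$. Evenness holds for $GL_2(\Fq)$, whose Sylow subgroup is abelian, and for $GL_3(\Fp)$ by work of Tezuka and Yagita (\cite{TY}). It was once conjectured for all finite groups. Kriz (\cite{Kriz}) and Kriz and Lee (\cite{KL}) disproved the conjecture at odd primes, for $n\geq 2$, by a calculation with the Sylow subgroup of $GL_4(\Fp)$. This is the closest earlier work. It does not decide the question for any general linear group, because the cohomology of a group is only a summand in that of its Sylow subgroup. That summand can be very small: Quillen (\cite{Quillen}) showed that $BGL_\infty(\Fq)$ is mod $p$ acyclic. We know of no published example of a general linear group or a finite simple group with odd Morava $K$-theory.

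Our main result shows that, in the defining characteristic, odd classes and large torsion are the rule. Let $\Omega$ be one of $SL_d(\Fq)$, $Sp_d(\Fq)$, $\Omega^\epsilon_d(\Fq)$ (with $q$ odd if $d$ is odd) and $SU_d(\Fq)$. Let $\mathbb{F}^d$ be its natural module, so that $\mathbb{F}=\mathbb{F}_{q^2}$ in the unitary case and $\mathbb{F}=\Fq$ otherwise. By a \emph{classical group of dimension $d$ over $\Fq$} we mean a group between $\Omega$ and $GL_d(\mathbb{F})$, or the quotient of such a group by a group of scalars.

\begin{theorem}\label{main}
There are absolute constants $C,\varepsilon>0$ with the following property. Let $p$ be any prime, let $q$ be a power of $p$ and let $G$ be a classical group of dimension $d\geq Cp^{3/2}$ over $\Fq$. Then, at every height $n\geq 3$,
\begin{enumerate}
\item $E^*(BG)$ contains an element of finite additive order at least $q^{\varepsilon d^2/p^3}$;
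\item $E^*(BG)$ is not detected on the abelian subgroups of $G$;
\item $K(n)^*(BG)$ is non-zero in odd degrees.
\end{enumerate}
In particular these hold for $GL_d(\Fq)$, and for every finite simple group of Lie type in characteristic $p$ whose rank is at least $Cp^{3/2}$.
\end{theorem}

The bound on $d$ depends neither on $n$ nor on the size of the field, and $p=2$ is included. At height one every finite group has even $K$-theory. Height two is not settled here.

\subsection{Outline}

Chapter \ref{ch:prelim} states the known results that we use.

In Chapter \ref{ch:groups} we construct a family of homomorphisms $\Zp^3\to G$ of bounded exponent, whose size is at least a fixed positive power of $|G|$. They are rigid, in the sense that any two independent generators leave very little freedom for the leading term of a third. That commuting matrices carry so much information goes back to Gelfand and Ponomarev (\cite{GP}).

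In Chapter \ref{ch:char} we prove an inequality valid for every finite group (Theorem \ref{criterion}). The idea is that a rigid homomorphism gives a part of $\operatorname{Spec}E^0(BG)$ which can be separated from the rest, away from codimension two, at the cost of a small power of $p$. If $E^*(BG)$ has little torsion, the separating function extends to a cohomology class. All the resulting classes are visible on one skeleton of $BG$, and this limits their number. The geometric picture comes from Greenlees and Strickland (\cite{GS}), and extension across codimension two is used as in Hartshorne's connectedness theorem (\cite{Hartshorne}).

In Chapter \ref{ch:main} we combine these to prove Theorem \ref{main}. One step evaluates a transfer on a subgroup that determines a unique flag, a device used in ordinary cohomology by Sprehn (\cite{Sprehn}). We finish by showing that, for $n\geq 2$, the $E$-theory of $GL_a(\Fq)$ is a summand in that of $GL_d(\Fq)$ for all large $d$ (Theorem \ref{retract}).

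\section{Notational conventions}

\begin{itemize}
\item We write $q=p^r$, $k=\Fq$ and $k'=\mathbb{F}_{q^3}$.
\item We have $E^0=\Zp[[u_1,\ldots,u_{n-1}]]$, with maximal ideal $\fm$. We write $E_n$ when the height needs to be shown.
\item For $n\geq2$ we let $v$ be the coefficient of $t^p$ in the $p$-series $[p](t)$. It is congruent to $u_1$ modulo $p$, so it is not divisible by $p$.
\item We put $\Lambda=\Zp^n$, and write $\Rep(\Lambda,G)$ for the set of conjugacy classes of homomorphisms $\Lambda\to G$.
\item The rank of an elementary abelian $p$-group is its dimension over $\Fp$.
\item For a graded vector space $M$ we put $M_{\geq i}=\bigoplus_{j\geq i}M_j$.
\end{itemize}

\chapter{Preliminaries}\label{ch:prelim}

In this chapter $G$ is any finite group.

\section{The $E$-theory of classifying spaces}

\begin{prop}\label{basic}
\begin{enumerate}
\item $E^*(BG)$ is finitely generated over $E^*$, and $E^0(BG)$ is a local ring.
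\item If $K(n)^*(BG)$ lies in even degrees then $E^*(BG)$ is free over $E^*$.
\item $E^*(B(\mathbb{Z}/p^\kappa)^j)=E^*[[x_1,\ldots,x_j]]/([p^\kappa](x_1),\ldots,[p^\kappa](x_j))$, where the $x_i$ are the Euler classes of the standard characters. This is free over $E^*$, and $x_i^{p^{n\kappa}}$ is zero modulo $\fm$.
\item The $E$-module spectrum $X=F(BG_+,E)$ is equivalent to its dual $F_E(X,E)$.
\end{enumerate}
\end{prop}
\begin{proof}
For parts 1--3 see \cite[Corollary 4.4]{GS}, \cite[Proposition 3.5]{Str98} and \cite[Section 5]{HKR}; they are collected in \cite[Chapter 4]{Marsh}. By \cite{Str00}, the spectrum $L_{K(n)}\Sigma^\infty BG_+$ is dualisable and self-dual in the $K(n)$-local category. Hence $X\simeq L_{K(n)}(E\wedge BG_+)$, and the $E$-linear dual of the latter is $X$.
\end{proof}

\begin{defn}
We let $s_n(G)$ be the least $s\geq0$ such that $p^s$ annihilates all the $p$-power torsion in $E_n^*(BG)$. It is finite, by finite generation.
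\end{defn}

\section{Generalised characters}

Let $D$ be the domain obtained from $E^0$ by adjoining the roots of all the series $[p^\kappa](t)$ in an algebraic closure of its field of fractions. It is integral over $E^0$, and $L=D[1/p]$ is faithfully flat over $E^0[1/p]$. We fix an identification of the group of these roots with $\Hom_{\mathrm{cts}}(\Lambda,S^1)$.

\begin{prop}[{\cite[Theorems C and D]{HKR}}]\label{HKR}
Each $\alpha\in\Rep(\Lambda,G)$ gives an $E^0$-algebra map $E^0(BG)\to D$, written $f\mapsto f(\alpha)$ and natural in $G$, with the following properties.
\begin{enumerate}
\item The Euler class of $\chi:G\to S^1$ is sent to the root corresponding to $\chi\alpha$.
\item These maps identify $L\otimes_{E^0}E^0(BG)$ with the ring of functions $\Rep(\Lambda,G)\to L$. Also $L\otimes_{E^0}E^1(BG)=0$.
\item If $H\leq G$ and $f\in E^0(BH)$ then $(\tr_H^Gf)(\alpha)=\sum f(g^{-1}\alpha g)$, summed over the cosets $gH$ for which $g^{-1}\alpha(\Lambda)g\leq H$.
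\end{enumerate}
\end{prop}

It follows that $E^0(BG)[1/p]$ is projective over $E^0[1/p]$, that its elements are determined by their values, and that $E^1(BG)$ consists of $p$-power torsion.

\section{Changing the height}

\begin{prop}[Barthel and Stapleton, \cite{BS}]\label{BS}
For $0<t<n$ there is a ring $C_t$, flat over $E_n^0$ and faithfully flat over $E_t^0$, with
\[
C_t\otimes_{E_n^0}E_n^*(BG)\simeq\prod_{\beta\in\Rep(\Zp^{n-t},G)}C_t\otimes_{E_t^0}E_t^*(BZ_G(\beta)),
\]
where $Z_G(\beta)$ is the centraliser of the image of $\beta$.
\end{prop}

\begin{lem}\label{height}
For $n\geq3$ we have $s_n(G)\geq s_3(G)$.
\end{lem}
\begin{proof}
The $p$-power torsion in a module is killed by $p^s$ exactly when $\ker(p^s)=\ker(p^{s+1})$. This condition is preserved by flat base change, passes to summands and descends along faithfully flat maps. For $n>3$, apply Proposition \ref{BS} with $t=3$ and take the factor where $\beta$ is trivial.
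\end{proof}

\section{The size of ordinary cohomology}

\begin{lem}\label{betti}
If the Sylow $p$-subgroups of $G$ have order at most $p^m$, and $0<\delta<1$, then
\[
\sum_{i\leq t}\dim H^i(G;\Fp)\leq\delta^{-t}(1-\delta)^{-m}.
\]
\end{lem}
\begin{proof}
By transfer we may take $G$ to be a $p$-group. It is built from at most $m$ central extensions by $\mathbb{Z}/p$. The spectral sequences of these extensions bound the Poincar\'e series of $G$ by $(1-z)^{-m}$, coefficient by coefficient. Now put $z=\delta$.
\end{proof}

\chapter{Some abelian $p$-subgroups of the classical groups}\label{ch:groups}

This chapter is linear algebra. We take $\Lambda=\Zp^3$ and fix an integer $a\geq4$.

\section{A family of graded modules}

Write $e_{i,j}$ for the $a\times a$ matrix units and put $A=\sum_i e_{i,i+1}$. Let $\cB$ be the set of strictly upper triangular matrices over $k$ that are symmetric about the antidiagonal and agree with $e_{1,2}+e_{a-1,a}$ on the first superdiagonal. There are $(a-1)(a-2)/2$ entries above that superdiagonal, so
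\[
|\cB|\geq q^{(a-1)(a-2)/4}.
\]

\begin{lem}\label{commutant}
For $B\in\cB$, the matrices over $k'$ that commute with both $A$ and $B$ form a $k'$-space of dimension at most $3$.
\end{lem}
\begin{proof}
Such a matrix is a polynomial in $A$. Subtract its constant term, and suppose that the lowest remaining term is $cA^j$ with $c\neq0$ and $j\leq a-3$. The commutator with $B$ then has $(j+1)$st superdiagonal $c(e_{a-1-j,a}-e_{1,j+2})$, which is non-zero. So the matrix lies in the span of $1$, $A^{a-2}$ and $A^{a-1}$.
\end{proof}

Let $S=k'[x,y]$, graded with $x$ and $y$ in degree one, and let $\fn=(x,y)$. For $B\in\cB$ define
\[
\Psi_B=x^4+x^2y^2A+y^4B,\qquad P_B=S^a/\Psi_BS^a,\qquad M_B=P_B/y^6P_B.
\]
Since $\Psi_B$ is monic in $x$, the module $P_B$ is free over $k'[y]$ on the elements $x^ie_l$ with $0\leq i<4$, where $e_1,\ldots,e_a$ is the standard basis of $S^a$. Thus $M_B$ has $k'$-basis $\{x^iy^je_l\mid i<4,\ j<6\}$. It lies in degrees $0$ to $8$ and has dimension $72a$ over $k$. Also $\det\Psi_B=x^{4a}$, so $x^{4a}$ annihilates $P_B$.

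\begin{lem}\label{dual}
Grade $M_B^*=\Hom_k(M_B,k)$ so that $(M_B^*)_i$ is dual to $(M_B)_{8-i}$. Then $M_B^*\simeq M_B$ as graded $S$-modules. Further, $\fn^iM_B=(M_B)_{\geq i}$ and $\ann_{M_B}(\fn^i)=(M_B)_{\geq9-i}$.
\end{lem}
\begin{proof}
The trace identifies $M_B^*$ with $\Hom_{k'}(M_B,k')$, which by local duality is $\Ext^2_S(M_B,S)$ up to a shift of grading. As $\Psi_B$ is injective and $y$ is regular on $P_B$, the Koszul complex of the commuting endomorphisms $\Psi_B$ and $y^6$ of $S^a$ is a free resolution of $M_B$. Hence
\[
\Ext^2_S(M_B,S)\simeq S^a/(\Psi_B^TS^a+y^6S^a).
\]
Both $A$ and $B$ are symmetric about the antidiagonal, so reversing the order of the basis turns $\Psi_B^T$ into $\Psi_B$. This proves the first claim. The formula for $\fn^iM_B$ holds because $M_B$ is generated in degree zero, and the formula for the annihilator is its dual.
\end{proof}

Choose a basis $\eta_1,\eta_2,\eta_3$ for $k'$ over $k$, and let $Z$ be its span over $\Fp$. For $\eta\in Z$ put
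\[
\ell(\eta)=\eta^qx+\eta y\in S_1.
\]
This is additive in $\eta$. If $\eta,\eta'\in Z$ are independent over $\Fp$ then they are independent over $k$. As $[k':k]$ is prime, $\eta/\eta'$ is then moved by every non-trivial $\rho\in\Gal(k'/k)$, so that
\begin{equation}\label{moore}
\rho(\eta')\eta-\rho(\eta)\eta'\neq0\qquad\text{for }\rho\neq1.
\end{equation}
Taking $\rho$ to be the $q$th power map shows that $\ell(\eta)$ and $\ell(\eta')$ form a $k'$-basis of $S_1$.

\begin{lem}\label{homs}
Let $B,B'\in\cB$ and let $\eta,\eta'\in Z$ be independent. Let $\phi:M_B\to M_{B'}$ be a $k$-linear map of degree $j\in\{0,1\}$ that commutes with $\ell(\eta)$ and $\ell(\eta')$. Then $\phi$ is $S$-linear. It is induced by a matrix $X$ if $j=0$, and by $xX+yX'$ if $j=1$, where $X$ and $X'$ are solutions over $k'$ of
\[
XA=AX,\qquad XB=B'X.
\]
\end{lem}
\begin{proof}
A $k$-linear map between $k'$-vector spaces is uniquely a sum of $\rho$-semilinear maps $\phi_\rho$, one for each $\rho\in\Gal(k'/k)$. By uniqueness, each $\phi_\rho$ has degree $j$ and commutes with $\ell(\eta)$ and $\ell(\eta')$. So $\phi_\rho$ is semilinear for the automorphism $\tilde\rho$ of $S$ that extends $\rho$ and fixes these two linear forms. Now $P_B$ has generators in degree $0$ and relations in degree $4$, and $P_{B'}\to M_{B'}$ is bijective in degrees up to $5$. Hence $\phi_\rho$ lifts to a $\tilde\rho$-semilinear map $P_B\to P_{B'}$.

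Suppose that $\rho\neq1$. The form $\eta'\ell(\eta)-\eta\ell(\eta')$ is a multiple of $x$, so it is nilpotent on $P_B$. The image of the lifted map is therefore killed by a power of
\[
w=\rho(\eta')\ell(\eta)-\rho(\eta)\ell(\eta').
\]
By (\ref{moore}), the coefficient of $y$ in $w$ is non-zero. On $P_{B'}$ the element $y$ is injective and $x$ is nilpotent, so $w$ is injective there. Thus $\phi_\rho=0$.

So $\phi=\phi_1$ is $S$-linear. It is induced by a matrix $\Phi$ of forms of degree $j$, and $\Phi\Psi_B=\Psi_{B'}\Phi'$ for another such matrix $\Phi'$. If $j=0$, the coefficients of $x^4$, $x^2y^2$ and $y^4$ give $\Phi'=\Phi$ and the stated equations. If $j=1$, write $\Phi=xX+yX'$. The coefficients of $x^5$, $x^3y^2$ and $xy^4$ give the equations for $X$, and those of $x^4y$, $x^2y^3$ and $y^5$ give them for $X'$.
\end{proof}

\section{The associated representations of $\Lambda$}\label{sec:reps}

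Using the bases above, we identify every $M_B$ with one graded $k$-vector space $M$. Let $c\in\{1,2\}$, let $T$ be a $k$-vector space of dimension at most $290$ placed in degree $4$, and put
\[
N=(M\oplus M^*)^c\oplus T.
\]
The group $SL(M)$ acts on $N$, trivially on $T$. We let the $i$th generator of $\Lambda$ act on $M=M_B$ as $1+\ell(\eta_i)$, and so obtain a homomorphism
\[
\alpha_B:\Lambda\to SL(M)\to GL(N).
\]
Let $p^\kappa$ be the least power of $p$ that is at least $9$. Since $\fn^9M_B=0$, the map $\alpha_B$ is trivial on $p^\kappa\Lambda$.

Let $\Gamma$ be the group of graded automorphisms of $N$. Let $H$ be the group of $g\in GL(N)$ with $(g-1)N_{\geq i}\subseteq N_{\geq i+1}$ for all $i$. The stabiliser of the flag $(N_{\geq i})$ is $\Gamma\ltimes H$. Let $Y$ be the additive group of endomorphisms of $N$ of degree one. Taking the degree one component of $g-1$ defines a homomorphism
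\[
\sigma:H\to Y.
\]
If $g,g'\in H$ commute then $\sigma(g)$ and $\sigma(g')$ commute as endomorphisms of $N$, as one sees from the degree two component of $(g-1)(g'-1)$. The image of $\alpha_B$ lies in $H$, and we put $V_B=\sigma\alpha_B(\Lambda)\leq Y$.

\begin{prop}\label{rigid}
The group $V_B$ has rank $3$, and the following hold.
\begin{enumerate}
\item There is a subgroup $W_B$ with $V_B\leq W_B\leq Y$ and $|W_B|\leq q^{288}$ which contains every element of $Y$ that commutes with some rank two subgroup of $V_B$.
\item The stabiliser of $V_B$ under conjugation by $\Gamma$ has order at most $q^{90000}$.
\item If $g\in GL(N)$ and $g^{-1}\alpha_B(\Lambda)g\leq H$, then $g\in\Gamma\ltimes H$.
\item The groups $V_B$ fall into at least $q^{(a-1)(a-2)/4-3a-9}$ classes under conjugation by $\Gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
Identify $\Lambda/p$ with $Z$ by sending the $i$th generator to $\eta_i$. Then $\sigma\alpha_B(\eta)$ acts as $\ell(\eta)$ on $M_B$, as $-\ell(\eta)$ on $M_B^*$ and as zero on $T$. We apply Lemma \ref{dual} to $M_B^*$ and change signs in odd degrees. This shows that, as a graded space with these operators,
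\begin{equation}\label{split}
N\simeq M_B^{2c}\oplus T,
\end{equation}
with $\eta$ acting as $\ell(\eta)$ on each copy of $M_B$. In particular $V_B$ has rank $3$.

Let $\eta,\eta'$ be independent, and consider an endomorphism of $N$ of degree $0$ or $1$ commuting with both. The operators $\ell(\eta)$ and $\ell(\eta')$ generate $M_B$ from its degree zero part, so the components $M_B\to T$ vanish. Their common kernel in $M_B$ lies in degree $8$, so the components $T\to M_B$ vanish. The components $M_B\to M_B$ are $S$-linear by Lemma \ref{homs}. So the endomorphism commutes with all of $V_B$. By Lemmas \ref{commutant} and \ref{homs}, such endomorphisms form a $k$-space of dimension at most $16\cdot18=288$ in degree one, and at most $16\cdot9+290^2$ in degree zero.

Taking $W_B$ to be the space in degree one proves part 1. The stabiliser in part 2 maps to $GL(V_B)$, which has order less than $p^9$, and the kernel lies in the space in degree zero. This proves part 2.

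For part 3, let $I$ be the augmentation ideal of $k[\Lambda/p^\kappa]$, acting through $\alpha_B$. Its three standard generators act on $M_B$ as $\ell(\eta_i)$ and on $M_B^*$ as $-\ell(\eta_i)(1+\ell(\eta_i))^{-1}$. So on these modules the powers of $I$ have the same images and annihilators as the powers of $\fn$. Lemma \ref{dual} gives
\[
N_{\geq i}=\ann_N(I^{9-i})\quad(1\leq i\leq4),\qquad N_{\geq i}=I^iN\quad(5\leq i\leq8).
\]
The hypothesis on $g$ says that $I\,gN_{\geq i}\subseteq gN_{\geq i+1}$ for all $i$. Hence $I^iN\subseteq gN_{\geq i}\subseteq\ann_N(I^{9-i})$, and comparing dimensions gives $gN_{\geq i}=N_{\geq i}$.

For part 4, suppose first that $\sigma\alpha_B$ and $\sigma\alpha_{B'}$ are $\Gamma$-conjugate as homomorphisms. By (\ref{split}) and the Krull--Schmidt theorem, $M_B$ and $M_{B'}$ are isomorphic as graded spaces with operators. Lemma \ref{homs} then gives $B'=XBX^{-1}$ with $X\in k'[A]$. For a given $B$ this allows at most $q^{3a}$ matrices $B'$. Conjugacy of $V_B$ and $V_{B'}$ means conjugacy of the homomorphisms after an automorphism of $\Lambda/p$. So each class accounts for at most $p^9q^{3a}$ elements of $\cB$.
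\end{proof}

\chapter{Generalised characters and torsion}\label{ch:char}

Throughout this chapter the height is $n=3$ and $G$ is any finite group.

\begin{defn}
A function $f:\Rep(\Lambda,G)\to L$ is a \emph{character} if it comes from an element of $E^0(BG)$. It is an \emph{almost character} if $p^tf$ and $v^tf$ are both characters for some $t\geq0$.
\end{defn}

Almost characters are preserved by restriction, and by the transfer formula of Proposition \ref{HKR}. The main result of the chapter is the following.

\begin{theorem}\label{criterion}
Let $\alpha_1,\ldots,\alpha_R:\Lambda\to G$ be homomorphisms that are trivial on $p^\kappa\Lambda$, where $\kappa\geq1$. Let $f_1,\ldots,f_R$ be almost characters such that $f_i(\alpha_j)=0$ for $i\neq j$, and each $f_i(\alpha_i)$ is an integer not divisible by $p^w$. Put $b=w+2s_3(G)$. Then
\[
R\leq b\sum_{i\leq14bp^{3\kappa}}\dim H^i(G;\Fp).
\]
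\end{theorem}

Before proving it we explain how almost characters arise.

\section{Constructing almost characters}

\begin{lem}\label{cut}
There are classes $c_0,c_1\in E^0(B(\mathbb{Z}/p)^2)$ that vanish at every surjection $\Lambda\to(\mathbb{Z}/p)^2$ and whose values at the trivial homomorphism are $p$ and $v$ respectively.
\end{lem}
\begin{proof}
Let $g(t)=[p](t)$. Its $j$th divided difference
\[
g[t_0,\ldots,t_j]=\sum_{i=0}^j\frac{g(t_i)}{\prod_{l\neq i}(t_i-t_l)}
\]
lies in $E^0[[t_0,\ldots,t_j]]$, and its constant term is the coefficient of $t^j$ in $g$. Indeed, the divided difference of $t^m$ is the complete symmetric polynomial of degree $m-j$, or zero if $m<j$. Also, the product of $g[t_0,\ldots,t_j]$ with $\prod_{i<l}(t_i-t_l)$ lies in the ideal generated by the $g(t_i)$.

Choose $p+1$ distinct homomorphisms $(\mathbb{Z}/p)^2\to S^1$, with Euler classes $y_0,\ldots,y_p$. Put $c_0=g[y_0,y_1]$ and $c_1=g[y_0,\ldots,y_p]$. The values at the trivial homomorphism are as stated. Since $g(y_i)=0$, both classes are annihilated by $\prod_{i<l}(y_i-y_l)$. If $\alpha$ is surjective, the $y_i(\alpha)$ are distinct elements of the domain $D$, and so $c_0(\alpha)=c_1(\alpha)=0$.
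\end{proof}

\begin{prop}\label{gap}
Let $z\in E^0(BG)$ and let $\tau$ be a homomorphism from $G$ to an elementary abelian $p$-group $Y$. Suppose that $z(\alpha)=0$ whenever $\tau\alpha(\Lambda)$ has rank exactly one. Then the function
\[
f(\alpha)=\begin{cases}z(\alpha)&\text{if $\tau\alpha$ is trivial,}\\0&\text{otherwise}\end{cases}
\]
is an almost character.
\end{prop}
\begin{proof}
Let $\phi$ range over the $t=|Y|^2$ homomorphisms $Y\to(\mathbb{Z}/p)^2$, and put
\[
z_j=z\prod_\phi(\phi\tau)^*c_j\qquad(j=0,1).
\]
If $\tau\alpha$ is trivial then $z_0(\alpha)=p^tz(\alpha)$ and $z_1(\alpha)=v^tz(\alpha)$. If its image has rank one, both values vanish by hypothesis. If its image has rank at least two, some $\phi\tau\alpha$ is surjective, and both values vanish by Lemma \ref{cut}. So $z_0$ and $z_1$ have characters $p^tf$ and $v^tf$.
\end{proof}

\section{From almost characters to characters}

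\begin{prop}\label{extend}
If $f$ is an almost character and $s=s_3(G)$, then $p^{2s}f$ is a character.
\end{prop}
\begin{proof}
Let $X=F(BG_+,E)$. By \cite[Theorem IV.4.1]{EKMM} and Proposition \ref{basic} there is a spectral sequence
\[
\Ext^*_{E_*}(\pi_*X,E_*)\Longrightarrow\pi_*F_E(X,E)\simeq\pi_*X.
\]
As $E^0$ is regular of dimension three, only $\Ext^0,\ldots,\Ext^3$ occur. Consider the edge map
\[
\theta:E^0(BG)\to\Hom_{E^0}(E^0(BG),E^0).
\]
Its image is the set of elements on which $d_2$ and $d_3$ vanish. The target of $d_2$ is $\Ext^2_{E^0}(E^1(BG),E^0)$, and the target of $d_3$ is a quotient of $\Ext^3_{E^0}(E^0(BG),E^0)$.

The first of these groups is killed by $p^s$, because $E^1(BG)$ is. For the second, let $Q$ be the $p$-power torsion in $E^0(BG)$. Then $p$ is regular on $E^0(BG)/Q$, so this module has projective dimension at most two by the Auslander--Buchsbaum formula. Hence $\Ext^3_{E^0}(E^0(BG),E^0)$ embeds in $\Ext^3_{E^0}(Q,E^0)$, and it too is killed by $p^s$. So $p^{2s}$ annihilates the cokernel of $\theta$. In particular $\theta[1/p]$ is a surjection between projective modules of the same finite rank, and is therefore an isomorphism.

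Regard $f$ as an element of $E^0(BG)[1/p]$. Then $\theta(f)$ is a linear map $E^0(BG)\to E^0[1/p]$, and $v^t\theta(f)$ takes values in $E^0$ for some $t$. Since $p$ is a prime element of $E^0$ not dividing $v$, the map $\theta(f)$ itself takes values in $E^0$. Thus $p^{2s}\theta(f)=\theta(f')$ for some $f'\in E^0(BG)$. By injectivity of $\theta[1/p]$, the character of $f'$ is $p^{2s}f$.
\end{proof}

\section{Counting characters}

Fix $b\geq1$, and let $h$ be the $E$-module spectrum $E/(p^b,u_1,u_2)$ formed by taking cofibres in turn. Its coefficient groups are $\mathbb{Z}/p^b$ in even degrees and zero in odd degrees. Put $\Pi=\Lambda/p^\kappa\Lambda$. As $E^*(B\Pi)$ is free, we have
\[
h^*(B\Pi)=E^*(B\Pi)/(p^b,u_1,u_2).
\]

\begin{lem}\label{skeleton}
There is a finite complex $U$ of dimension less than $14bp^{3\kappa}$ with a map $U\to B\Pi$ that is injective in $h$-cohomology.
\end{lem}
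\begin{proof}
Put $j=bp^{3\kappa}$. Let $\xi_1,\xi_2,\xi_3$ be the standard line bundles over $B\Pi$, with Euler classes $x_1,x_2,x_3$. By Proposition \ref{basic}, the ideal $\mathfrak{a}=(x_1^j,x_2^j,x_3^j)$ annihilates $h^*(B\Pi)$. Put $U_0=B\Pi$, and for $i=1,2,3$ let $U_i$ be the sphere bundle over $U_{i-1}$ of the sum of $2^{i-1}j$ copies of $\xi_i$.

Suppose that $\mathfrak{a}^{2^{i-1}}$ annihilates $h^*(U_{i-1})$. The Euler class of the $i$th bundle lies in this ideal, so the Gysin sequence is a short exact sequence of $E^*(B\Pi)$-modules. Thus $h^*(U_{i-1})$ injects into $h^*(U_i)$, with cokernel a shifted copy of $h^*(U_{i-1})$. In particular $\mathfrak{a}^{2^i}$ annihilates $h^*(U_i)$. By induction, $h^*(B\Pi)$ injects into $h^*(U_3)$.

Finally, $\Pi$ acts freely on $S^{2j-1}\times S^{4j-1}\times S^{8j-1}$. The space $U_3$ is homotopy equivalent to the quotient, which is a closed manifold of dimension $14j-3$.
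\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\mathcal{O}$ be the integral closure of $\Zp$ in $\overline{\mathbb{Q}}_p$. As $D$ is integral over $E^0$, the map $E^0\to\Zp$ killing $u_1$ and $u_2$ extends to a ring map $\omega:D\to\mathcal{O}$. Define
\[
\psi:E^0(BG)\to(\mathcal{O}/p^b)^R,\qquad\psi(f)=\big(\omega(f(\alpha_i))\big)_{i=1}^R.
\]
By Proposition \ref{extend}, each $p^{2s_3(G)}f_i$ is the character of a class. The image of this class under $\psi$ is non-zero in the $i$th coordinate and zero in the others. So the image of $\psi$ has at least $p^R$ elements.

Each $\alpha_i$ factors through $\Pi$, so the $i$th coordinate of $\psi$ factors through the resulting map $E^0(BG)\to h^0(B\Pi)$. Put $t=14bp^{3\kappa}$. Each composite $U\to B\Pi\to BG$ can be deformed into the $t$-skeleton $BG^{(t)}$. By Lemma \ref{skeleton}, $\psi$ therefore vanishes on every class that maps to zero in $h^0(BG^{(t)})$.

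So the image of $\psi$ is no larger than the image of $h^0(BG)$ in $h^0(BG^{(t)})$. By the Atiyah--Hirzebruch spectral sequence, the latter is filtered by subquotients of the groups $H^i(G;\mathbb{Z}/p^b)$, one for each even $i\leq t$. Each of these has order at most $|H^i(G;\Fp)|^b$, and the inequality follows.
\end{proof}

\chapter{The $E$-theory of the classical groups}\label{ch:main}

\section{Torsion and odd classes}

We keep $n=3$ and return to the notation of Section \ref{sec:reps}.

\begin{prop}\label{functions}
For each $B\in\cB$ there is an almost character $f_B$ of $GL(N)$ such that, for all $B'\in\cB$,
\[
f_B(\alpha_{B'})=|W_B|\cdot\big|\{g\in\Gamma\mid g^{-1}V_{B'}g=V_B\}\big|.
\]
\end{prop}
\begin{proof}
Write $V=V_B$ and $W=W_B$. Let $\mu$ be the M\"obius function of the lattice of subgroups of $V$, and put
\[
z'=\sum_{V'\leq V}\mu(V',V)\,|V'|\,\tr_{V'}^W(1)\in E^0(BW).
\]
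The value of $|V'|\tr_{V'}^W(1)$ at $\beta:\Lambda\to W$ is $|W|$ if $\beta(\Lambda)\leq V'$, and zero otherwise. So $z'(\beta)$ is $|W|$ if $\beta(\Lambda)=V$, and zero otherwise.

Choose an $\Fp$-linear projection $\pi:Y\to W$. Put $z=(\pi\sigma)^*z'\in E^0(BH)$ and $\tau=(1-\pi)\sigma:H\to Y$. We check the hypothesis of Proposition \ref{gap}. Suppose that $\alpha:\Lambda\to H$ has $z(\alpha)\neq0$, and that $\tau\alpha(\Lambda)$ has rank at most one. Then $\pi\sigma\alpha$ induces an isomorphism $\Lambda/p\to V$, and $\tau\alpha$ vanishes on a rank two subgroup of $\Lambda/p$. On that subgroup $\sigma\alpha=\pi\sigma\alpha$, so $\sigma\alpha(\Lambda)$ contains a rank two subgroup of $V$. The elements of $\sigma\alpha(\Lambda)$ commute with one another as endomorphisms of $N$. So they all lie in $W$, by part 1 of Proposition \ref{rigid}. Hence $\tau\alpha$ is trivial, as required.

Proposition \ref{gap} now gives an almost character of $H$ whose value at $\alpha$ is $|W|$ if $\sigma\alpha(\Lambda)=V$,  and zero otherwise. Let $f_B$ be its transfer to $GL(N)$. By part 3 of Proposition \ref{rigid}, the cosets contributing to $f_B(\alpha_{B'})$ are the $gH$ with $g\in\Gamma$. For these we have $\sigma(g^{-1}\alpha_{B'}(\Lambda)g)=g^{-1}V_{B'}g$, which gives the formula.
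\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A group of scalars has order prime to $p$, so factoring it out does not change mod $p$ cohomology, and hence does not change Morava $E$-theory or $K$-theory. We may therefore assume that $\Omega\leq G\leq GL_d(\mathbb{F})$. The Sylow $p$-subgroups of $G$ then have order at most $q^{d^2}$. We may also assume that $d$ exceeds any given absolute constant. Put
\[
a=\lfloor(d-2)/144\rfloor,\qquad e=72a=\dim_kM,\qquad c=[\mathbb{F}:k].
\]
In the symplectic, orthogonal and unitary cases, the natural module has Witt index at least $e$, so it contains a dual pair of totally singular subspaces of dimension $e$. Let $g\in SL_e(k)$ act on these by $g$ and by its inverse transpose, and trivially on their orthogonal complement. In the linear case use the same matrices. As $SL_e(k)$ is perfect, this embeds $SL(M)$ in $\Omega$. As a $k$-linear representation of $SL(M)$ we have
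\[
\mathbb{F}^d\simeq(M\oplus M^*)^c\oplus T=N,
\]
where $\dim_kT=c(d-2e)\leq290$. Thus $G$ is a subgroup of $GL(N)$ containing the image of every $\alpha_B$.

Choose one $B$ for each $\Gamma$-conjugacy class of groups $V_B$, and restrict the corresponding $f_B$ to $G$. By Propositions \ref{functions} and \ref{rigid}, we have $f_B(\alpha_{B'})=0$ for distinct chosen $B$ and $B'$, while $f_B(\alpha_B)$ is a positive integer less than $q^{10^5}$. So Theorem \ref{criterion} applies, with $w=10^5r$. The number of chosen matrices satisfies
\[
R\geq q^{(a-1)(a-2)/4-3a-9}\geq q^{2\gamma d^2},\qquad\text{where }\gamma=5\cdot10^{-6},
\]
because $d$ is large and $2\gamma<1/(4\cdot144^2)$. Also $p^\kappa<9p$. Define $\delta$ by $(1-\delta)^{-1}=2^\gamma$, and put $b=10^5r+2s_3(G)$. Theorem \ref{criterion} and Lemma \ref{betti} give
\[
q^{2\gamma d^2}\leq b\,\delta^{-14\cdot9^3bp^3}\,2^{\gamma rd^2}\leq p^{C_0bp^3}q^{\gamma d^2},
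\]
where $C_0=1+14\cdot9^3\log_2(1/\delta)$ is an absolute constant. Therefore
\[
2s_3(G)\geq r\left(\frac{\gamma d^2}{C_0p^3}-10^5\right).
\]
Take $C$ large enough that $\gamma C^2\geq2\cdot10^5C_0$, and put $\varepsilon=\gamma/(4C_0)$. For $d\geq Cp^{3/2}$ we obtain $s_3(G)\geq\varepsilon rd^2/p^3$. By Lemma \ref{height} the same bound holds for $s_n(G)$ whenever $n\geq3$. This is part 1.

The $E$-theory of a finite abelian group is free, so torsion classes restrict to zero on all abelian subgroups. This gives part 2. Part 3 follows from part 2 of Proposition \ref{basic}, since $E^*(BG)$ is not free. Finally, a simple group of Lie type of rank greater than $8$ is a classical group whose dimension exceeds its rank.
\end{proof}

\section{Comparing different dimensions}

We end with a result that also holds at height two. It is in contrast with Quillen's theorem, according to which the standard inclusions of general linear groups eventually kill every class of positive degree in mod $p$ homology.

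\begin{theorem}\label{retract}
Let $n\geq2$, let $q$ be a power of $p$ and let $a\geq1$. For all sufficiently large $d$, the spectrum $L_{K(n)}\Sigma^\infty BGL_a(\Fq)_+$ is a retract of $L_{K(n)}\Sigma^\infty BGL_d(\Fq)_+$.
\end{theorem}

We use the $K(n)$-local transfer along an arbitrary map $\phi$ of finite groupoids (\cite{Str00}, \cite{HL}), and write $\phi_!$ for its effect in $E$-theory. These maps are functorial, are additive over components, commute with homotopy pullback and satisfy $\phi_!(\phi^*(f)f')=f\phi_!(f')$. If $\phi$ is the map from a finite abelian $p$-group $P$ to the trivial group, then $\phi_!(1)=|P|^{n-1}$.

\begin{proof}
Write $k^d=U\oplus U'$ with $\dim U=a$. Let $H_1=GL(U)\ltimes\Hom(U',U)$ be the group of automorphisms that preserve $U$ and act trivially on $k^d/U$, and let $H_2$ be the stabiliser of $U'$. We have inclusions $\iota_j:H_j\to GL_d(k)$. We also have projections $\pi_j:H_j\to GL(U)$, given by the actions on $U$ and on $k^d/U'$ respectively. It suffices to show that
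\[
\Theta=\pi_{2!}\,\iota_2^*\,\iota_{1!}\,\pi_1^*
\]
is an automorphism of $E^*(BGL(U))$, since all four maps are induced by maps of $K(n)$-local spectra.

By the pullback property, $\Theta$ is a sum over the $H_1$-orbits of subspaces $X\leq k^d$ of dimension $d-a$. The term for $X$ is $\rho_{2!}\rho_1^*$, where $\rho_1$ and $\rho_2$ give the actions of $\stab_{H_1}(X)$ on $U$ and on $k^d/X$. The complements of $U$ form a single orbit, whose term is the identity.

Every other orbit contains a subspace $X=I\oplus J$, where $I\leq U$ has dimension $i>0$ and $J\leq U'$ has codimension $i$. Write $U'=J\oplus J'$. Then
\[
\stab_{H_1}(X)=H_0\ltimes\Hom(J,I),\qquad H_0=\stab_{GL(U)}(I)\ltimes\Hom(J',U).
\]
The subgroup $\Hom(J,I)$ acts trivially on both $U$ and $k^d/X$. So $\rho_j=\bar\rho_j\phi$, where $\phi$ is the projection to $H_0$, and the term for $X$ is
\[
f\mapsto\bar\rho_{2!}\big(\phi_!(1)\,\bar\rho_1^*(f)\big).
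\]
Let $\nu_i\in E^0(BGL_i(k))$ be the transfer of $1$ along $GL_i(k)\ltimes k^i\to GL_i(k)$. The map $\phi$ is pulled back from the $(d-a-i)$-fold fibre power of this projection, so $\phi_!(1)$ is the pullback of $\nu_i^{d-a-i}$. The restriction of $\nu_i$ to the trivial group is $q^{i(n-1)}$, which lies in $\fm$ because $n\geq2$. The ring $E^0(BGL_i(k))/\fm$ is finite and local, so $\nu_i$ is nilpotent in it.

Thus $\Theta$ is the identity modulo $\fm$ once $d$ is large. By Nakayama's lemma it is surjective, and so it is an automorphism.
\end{proof}

\begin{rem}
We do not know whether $K(2)^*(BGL_d(\Fq))$ can have odd classes when $p\mid q$. Our construction needs three generators, two to make the module rigid and one to vary. By Theorem \ref{retract}, for each $q$ either there are no odd classes at height two for any $d$, or there are odd classes for all large $d$.
\end{rem}

\appendix
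\chapter{Glossary}

\begin{itemize}
\item $s_n(G)$ is the least $s$ for which $p^s$ kills the $p$-power torsion in $E_n^*(BG)$.
\item $\cB$ is a set of $a\times a$ matrices, and $M_B$ is the graded $k'[x,y]$-module attached to $B\in\cB$.
\item $N=(M\oplus M^*)^c\oplus T$ is the natural module, and $\alpha_B:\Lambda\to GL(N)$ is the representation given by $M_B$.
\item $\Gamma\ltimes H$ is the stabiliser of the flag $(N_{\geq i})$, and $\sigma:H\to Y$ takes the component of degree one.
\item $V_B=\sigma\alpha_B(\Lambda)$, and $W_B$ is the set of elements of $Y$ commuting with it.
\end{itemize}

\begin{thebibliography}{EKMM97}

\bibitem[BS16]{BS}
T.~Barthel and N.~Stapleton.
\newblock Centralizers in good groups are good.
\newblock {\em Algebr. Geom. Topol.}, 16:1453--1472, 2016.

\bibitem[EKMM97]{EKMM}
A.~D. Elmendorf, I.~Kriz, M.~A. Mandell and J.~P. May.
\newblock {\em Rings, modules, and algebras in stable homotopy theory}.
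\newblock Math. Surveys Monogr. 47, Amer. Math. Soc., 1997.

\bibitem[GP69]{GP}
I.~M. Gelfand and V.~A. Ponomarev.
\newblock Remarks on the classification of a pair of commuting linear transformations in a finite-dimensional space.
\newblock {\em Funct. Anal. Appl.}, 3:325--326, 1969.

\bibitem[GS99]{GS}
J.~P.~C. Greenlees and N.~P. Strickland.
\newblock Varieties and local cohomology for chromatic group cohomology rings.
\newblock {\em Topology}, 38:1093--1139, 1999.

\bibitem[Har62]{Hartshorne}
R.~Hartshorne.
\newblock Complete intersections and connectedness.
\newblock {\em Amer. J. Math.}, 84:497--508, 1962.

\bibitem[HKR00]{HKR}
M.~J. Hopkins, N.~J. Kuhn and D.~C. Ravenel.
\newblock Generalized group characters and complex oriented cohomology theories.
\newblock {\em J. Amer. Math. Soc.}, 13:553--594, 2000.

\bibitem[HL13]{HL}
M.~J. Hopkins and J.~Lurie.
\newblock Ambidexterity in $K(n)$-local stable homotopy theory.
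\newblock Preprint, 2013.

\bibitem[HMS19]{HMS}
S.~Hutchinson, S.~Marsh and N.~Strickland.
\newblock Chromatic (co)homology of finite general linear groups.
\newblock arXiv:1907.04970.

\bibitem[KL00]{KL}
I.~Kriz and K.~P. Lee.
\newblock Odd-degree elements in the Morava $K(n)$ cohomology of finite groups.
\newblock {\em Topology Appl.}, 103:229--241, 2000.

\bibitem[Kri97]{Kriz}
I.~Kriz.
\newblock Morava $K$-theory of classifying spaces: some calculations.
\newblock {\em Topology}, 36:1247--1273, 1997.

\bibitem[Mar09]{Marsh}
S.~J. Marsh.
\newblock {\em The Morava $E$-theories of finite general linear groups}.
\newblock PhD thesis, University of Sheffield, 2009. arXiv:1001.1949.

\bibitem[Qui72]{Quillen}
D.~Quillen.
\newblock On the cohomology and $K$-theory of the general linear groups over a finite field.
\newblock {\em Ann. of Math. (2)}, 96:552--586, 1972.

\bibitem[Spr15]{Sprehn}
D.~Sprehn.
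\newblock Nonvanishing cohomology classes on finite groups of Lie type with Coxeter number at most $p$.
\newblock {\em J. Pure Appl. Algebra}, 219:2396--2404, 2015.

\bibitem[Str98]{Str98}
N.~P. Strickland.
\newblock Morava $E$-theory of symmetric groups.
\newblock {\em Topology}, 37:757--779, 1998.

\bibitem[Str00]{Str00}
N.~P. Strickland.
\newblock $K(n)$-local duality for finite groups and groupoids.
\newblock {\em Topology}, 39:733--772, 2000.

\bibitem[Tan95]{Tanabe}
M.~Tanabe.
\newblock On Morava $K$-theories of Chevalley groups.
\newblock {\em Amer. J. Math.}, 117:263--278, 1995.

\bibitem[TY89]{TY}
M.~Tezuka and N.~Yagita.
\newblock Cohomology of finite groups and Brown--Peterson cohomology.
\newblock In {\em Algebraic topology (Arcata, 1986)}, Lecture Notes in Math. 1370, pages 396--408. Springer, 1989.

\end{thebibliography}

\end{document}
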